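\documentclass[11pt,a4paper]{amsart}
\usepackage[centering,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\e}{\varepsilon}
\newcommand{\wX}{\widetilde{X}}
\newcommand{\wG}{\widetilde{\Gamma}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}

\begin{document}

\title{Expansion for Central $L$-Values in Conductor-Dropping Regimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

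\begin{abstract}
We prove that the central values of Rankin--Selberg and triple product $L$-functions make the holomorphic Hecke cusp forms of each large weight into an expander graph, and that the cyclic moments of the triple product periods converge, in every order, to free cumulants.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Results}

Let $X \coloneqq \SL_2(\Z) \backslash \Hb$, with the measure $d\mu(z) = y^{-2} \, dx \, dy$ and the probability measure $\nu \coloneqq \frac{3}{\pi} \mu$. Let $\BB_k$ be an orthonormal basis of holomorphic Hecke cusp forms of even weight $k$. For $f,g \in \BB_k$, we write $F \coloneqq y^{k/2} f$ and $G \coloneqq y^{k/2} g$. Because $f$ and $g$ have the same weight, the conductors of $L(\frac{1}{2},f \otimes g)$ and $L(\frac{1}{2},f \otimes g \otimes u)$ drop; here $u$ is a fixed $L^2$-normalised even Hecke--Maa\ss{} cusp form.

Sharpening a bound of Blomer \cite{Blo12}, Humphries and Khan \cite{HK25} evaluated the second moment of $L(\frac{1}{2},f \otimes g)$ over $f \in \BB_k$, saving a power of $\log k$ in the error term. Their motivation is subconvexity, which is a statement of non-concentration: the convexity bound allows the single term $f = g$ to be as large as the whole moment, up to $k^{\e}$.

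We study non-concentration for arbitrary subfamilies. Could there be a set $A \subset \BB_k$, containing at most half of the forms, such that for $g \in A$ nearly all of the moment comes from $f \in A$? A subconvex bound would exclude this only for $|A| \leq k^{\delta}$, and even the pointwise Lindel\"{o}f bound would exclude it only for $|A| \leq k^{1 - \e}$. Our main result gives a uniform lower bound for the contribution from outside $A$, for sets of every size and in every large weight.

\begin{theorem}
\label{thm:gap}
Let $\psi : X \to \R$ be nonconstant and real-analytic, and suppose that its hyperbolic gradient satisfies $|\nabla \psi| \ll 1 + |\psi|$. There exists $c = c(\psi) > 0$ such that for all sufficiently large even $k$ and all $b : \BB_k \to \C$ with $\sum_f b_f = 0$,
\begin{equation}
\label{eqn:gap}
\sum_{f,g \in \BB_k} |b_f - b_g|^2 \, |\langle \psi G,F\rangle|^2 \geq c \sum_{f \in \BB_k} |b_f|^2.
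\end{equation}
\end{theorem}

\begin{corollary}
\label{cor:L}
For all sufficiently large even $k$ and every $A \subset \BB_k$ with $|A| \leq \frac{1}{2} |\BB_k|$,
\[\sum_{g \in A} \sum_{f \notin A} \frac{L\left(\frac{1}{2},f \otimes g\right)^2}{L(1,\ad f) L(1,\ad g)} \gg k |A|, \qquad \sum_{g \in A} \sum_{f \notin A} \frac{L\left(\frac{1}{2},f \otimes g \otimes u\right)}{L(1,\ad f) L(1,\ad g)} \gg_u k |A|.\]
\end{corollary}

The second bound is sharp up to the implied constant. Theorem \ref{thm:gap} also has consequences in which no sizes of $L$-values appear.

\begin{corollary}
\label{cor:graph}
Fix $u$ as above and a nonzero holomorphic cusp form $h$ for $\SL_2(\Z)$. There exists $c > 0$ such that the following hold for all sufficiently large even $k$.
\begin{enumerate}
\item Join $f,g \in \BB_k$ by an edge when $L(\frac{1}{2},f \otimes g \otimes u) \neq 0$. Every set $A$ with $|A| \leq \frac{1}{2} |\BB_k|$ has at least $c|A|$ neighbours outside $A$. In particular, this graph is connected and has diameter $O_u(\log k)$.
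\item If $V$ is a Hecke-stable space of cusp forms of weight $k$ with $\dim V \leq \frac{1}{2} |\BB_k|$, then the Hecke module generated by $hV$ has dimension at least $(1 + c) \dim V$.
\end{enumerate}
\end{corollary}

Duke \cite{Duk99} and Ghate \cite{Gha00} showed that a product of two eigenforms is an eigenform only for reasons of dimension. Part (2) is an analogue for Hecke modules of arbitrary dimension.

Our second result concerns moments of higher order. For bounded functions $\psi_i$ on $X$, the \emph{free cumulants} $\kappa$ are defined recursively by
\begin{equation}
\label{eqn:cumulants}
\nu(\psi_1 \cdots \psi_r) = \sum_{\rho} \kappa_{\rho}, \qquad \kappa_{\rho} \coloneqq \prod_{B \in \rho} \kappa(\psi_i : i \in B),
\end{equation}
where $\rho$ runs over the noncrossing partitions of $\{1,\ldots,r\}$; see \cite{NS06}.

\begin{theorem}
\label{thm:cyclic}
Fix $r \geq 1$ and bounded Lipschitz functions $\psi_1,\ldots,\psi_r$ on $X$. As $k \to \infty$, uniformly for $g \in \BB_k$, and with $f_0 = f_r = g$,
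\[\sum_{\substack{f_1,\ldots,f_{r - 1} \in \BB_k \\ f_0,f_1,\ldots,f_{r - 1} \text{ distinct}}} \prod_{i = 1}^{r} \langle \psi_i F_i,F_{i - 1}\rangle = \kappa(\psi_1,\ldots,\psi_r) + o(1).\]
\end{theorem}

For $\psi_i = u$, this evaluates a sum of $\asymp k^{r - 1}$ products of signed square roots of central values. The case $r = 1$ is the theorem of Holowinsky and Soundararajan \cite{HS10}, which is an input to the proof. The case $r = 2$, a quick consequence of their theorem, gives
\begin{equation}
\label{eqn:firstmoment}
\sum_{f \in \BB_k} \frac{L\left(\frac{1}{2},f \otimes g \otimes u\right)}{L(1,\ad f)} \sim \frac{6}{\pi^4} L(1,\ad u) L(1,\ad g) \, k
\end{equation}
for every $g$. This is the moment for which the method of \cite[Section 1.2]{HK25} cannot show that the main term dominates. The appearance of free cumulants for general $r$ is the pattern predicted for chaotic systems by Foini, Kurchan, and Pappalardi \cite{FK19,PFK22}.

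Like Humphries and Khan, we work with periods instead of approximate functional equations. To prove Theorem \ref{thm:gap}, we attach to $b$ the kernel $\sum_f b_f F(z) \overline{F(w)}$. If \eqref{eqn:gap} fails, the mass of this kernel concentrates on the hypersurface $\psi(z) = \psi(w)$. The Hecke relation at $2$ then forces the mass onto the diagonal and its mirror image. There the kernel yields an almost invariant vector for a Hecke operator, which contradicts the known spectral gap.

Propagating the support of a limit measure by a Hecke relation is an idea of Rudnick and Sarnak \cite{RS94}. Deducing expansion from a spectral gap on a space of operators is the method of Lubotzky and Zelmanov \cite{LZ08}. The organisation of the proof of Theorem \ref{thm:cyclic} by graphs and M\"{o}bius inversion is standard in free probability \cite{MS12,Mal20}. The extra difficulty here is that our matrix entries are only assumed to be $o(1)$, and we deal with it by packing spanning trees.

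\subsection{Generalisations and Limitations}

The proof of Theorem \ref{thm:cyclic} uses no arithmetic beyond \eqref{eqn:QUE} below, so it applies to any orthonormal bases of cusp forms with that property. The proof of Theorem \ref{thm:gap} uses only the case $f = g$ of \eqref{eqn:QUE} and the Hecke operator at $2$.

We fall short of the two goals that motivate \cite{HK25}. We do not obtain a power saving in their asymptotic formula. Nor do we obtain the bound $O_{\e}(k^{1 + \e})$ for the second moment of $L(\frac{1}{2},\ad f)$ in a single weight, towards which see \cite{KY23}. Our results imply no subconvex bound, and the constant in Theorem \ref{thm:gap} is not explicit, as it comes from a compactness argument.

\section{An Inequality for Moments of $L$-Functions}

\subsection{Known Results}

For each bounded continuous function $\psi$ on $X$,
\begin{equation}
\label{eqn:QUE}
\lim_{k \to \infty} \max_{f,g \in \BB_k} \left|\langle \psi G,F\rangle - \delta_{f = g} \, \nu(\psi)\right| = 0.
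\end{equation}
For smooth compactly supported $\psi$, this is due to Holowinsky and Soundararajan \cite{HS10} when $f = g$, and to Constantinescu \cite{Con21} and Huang \cite{Hua24} when $f \neq g$. The first case says that the probability measures $|F|^2 \mu$ converge to the probability measure $\nu$. It therefore extends to bounded continuous $\psi$ and to indicator functions of sets with null boundary. The second case then extends by approximation and the Cauchy--Schwarz inequality.

Let $t_u$ be the spectral parameter of $u$, and let $E^{\ast}(z,s) \coloneqq \pi^{-s} \Gamma(s) \zeta(2s) E(z,s)$ be the completed Eisenstein series. Unfolding and Watson's formula \cite[Theorem 3]{Wat02} give
\begin{align}
\label{eqn:RS}
\left|\left\langle E^{\ast}\left(\cdot,\tfrac{1}{2}\right) G,F\right\rangle\right|^2 & = \pi^3 \frac{\Gamma\left(k - \frac{1}{2}\right)^2}{\Gamma(k)^2} \frac{L\left(\frac{1}{2},f \otimes g\right)^2}{L(1,\ad f) L(1,\ad g)}, \\
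\label{eqn:Watson}
|\langle u G,F\rangle|^2 & = \frac{\pi^3}{2} \frac{\left|\Gamma\left(k - \frac{1}{2} + it_u\right)\right|^2}{\Gamma(k)^2} \frac{L\left(\frac{1}{2},f \otimes g \otimes u\right)}{L(1,\ad f) L(1,\ad g) L(1,\ad u)}.
\end{align}
Both ratios of gamma functions are asymptotic to $1/k$.

\subsection{Passage to a Kernel}

Given $b : \BB_k \to \C$, let
\[K(z,w) \coloneqq \sum_{f \in \BB_k} b_f F(z) \overline{F(w)}, \qquad \|b\|^2 \coloneqq \sum_{f \in \BB_k} |b_f|^2.\]

\begin{proposition}
\label{prop:kernel}
Let $\psi$ be as in Theorem \ref{thm:gap}, and put $\phi \coloneqq (\psi - i)^{-1}$. For $k$ sufficiently large,
\[\int_{X \times X} |\phi(z) - \phi(w)|^2 |K(z,w)|^2 \, d\mu(z) \, d\mu(w) \leq 2 \sum_{f,g \in \BB_k} |b_f - b_g|^2 |\langle \psi G,F\rangle|^2 + O_{\psi}\left(\frac{\|b\|^2}{k}\right).\]
\end{proposition}

Let $\HH_k$ be the span of the functions $F$, and let $P$ be the orthogonal projection onto $\HH_k$ from the square-integrable automorphic functions of weight $k$. Write $M_{\psi} \coloneqq P \psi P$ for the operator on $\HH_k$ with matrix entries $M_{\psi}(f,g) = \langle \psi G,F\rangle$. We denote the operator norm by $\|\cdot\|$ and the Hilbert--Schmidt norm by $\|\cdot\|_{\HS}$.

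\begin{lemma}
\label{lem:Toeplitz}
If $\psi_1,\psi_2$ are bounded and Lipschitz, then $\|[P,\psi_1]\|$ and $\|M_{\psi_1} M_{\psi_2} - M_{\psi_1 \psi_2}\|$ are $O(k^{-1/2})$. If $\psi$ and $\phi$ are as in Proposition \ref{prop:kernel}, then $\|M_{\phi} - (M_{\psi} - i)^{-1}\| = O(k^{-1/2})$.
\end{lemma}

\begin{proof}
The projection $P$ is given by integration over $\Hb$ against the Bergman kernel, which has absolute value $\frac{k - 1}{4\pi} \cosh(d/2)^{-k}$, where $d = d(z,w)$ is the hyperbolic distance. Fix $C > 0$. If this kernel is multiplied by a function on $X \times X$ that is $O(e^{Cd} - 1)$, then for large $k$, Schur's test bounds the norm of the resulting operator by a constant times
\[k \int_{0}^{\infty} (e^{Cd} - 1) \cosh(d/2)^{-k} \sinh d \, \mathrm{d}d \ll k^{-1/2}.\]
The multiplier $\psi_1(z) - \psi_1(w)$ gives the first claim, and the second follows from it.

The hypothesis on $\nabla \psi$ implies that $|\psi(z) - \psi(w)| \leq (1 + |\psi(w)|)(e^{Cd} - 1)$ for some $C$. In particular, $\psi$ has moderate growth, so $M_{\psi}$ is defined and self-adjoint. The operator $(\psi - i) P \phi - P$ corresponds to the multiplier $(\psi(z) - \psi(w))/(\psi(w) - i)$, and hence has norm $O(k^{-1/2})$. Thus $\|(M_{\psi} - i) M_{\phi} - 1\| \ll k^{-1/2}$, and the last claim follows since $\|(M_{\psi} - i)^{-1}\| \leq 1$.
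\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:kernel}]
Let $D$ be the operator with kernel $K$, so that $DF = b_f F$, $D = PDP$, and $\|D\|_{\HS} = \|b\|$. The integral in the proposition is
\[\|[\phi,D]\|_{\HS}^2 = \|[M_{\phi},D]\|_{\HS}^2 + \|(1 - P) \phi D\|_{\HS}^2 + \|D \phi (1 - P)\|_{\HS}^2.\]
As $\phi$ is bounded and Lipschitz, the last two terms are $O(\|b\|^2/k)$ by Lemma \ref{lem:Toeplitz}. With $Q \coloneqq (M_{\psi} - i)^{-1}$, we have $[Q,D] = -Q [M_{\psi},D] Q$, so the same lemma gives
\[\|[M_{\phi},D]\|_{\HS} \leq \|[M_{\psi},D]\|_{\HS} + O(k^{-1/2} \|b\|).\]
Finally, the entries of $[M_{\psi},D]$ are $(b_g - b_f) \langle \psi G,F\rangle$.
\end{proof}

\subsection{Deduction of the Corollaries}

Let $\Pi_A$ be the projection onto the span of the $F$ with $f \in A$. For $|A| \leq \frac{1}{2} |\BB_k|$, Theorem \ref{thm:gap} with $b = 1_A - |A|/|\BB_k|$ gives
\begin{equation}
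\label{eqn:cut}
\|(1 - \Pi_A) M_{\psi} \Pi_A\|_{\HS}^2 = \sum_{g \in A} \sum_{f \notin A} |\langle \psi G,F\rangle|^2 \geq \frac{c}{4} |A|.
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:L}]
The function $u$ has bounded gradient. As $y \to \infty$, the Fourier expansion shows that $E^{\ast}(z,\frac{1}{2}) \asymp \sqrt{y} \log y$, with gradient $O(\sqrt{y} \log y)$. So \eqref{eqn:cut} applies to both functions, and we conclude by \eqref{eqn:RS} and \eqref{eqn:Watson}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:graph}]
For each $f$, Bessel's inequality gives $\sum_g |\langle uG,F\rangle|^2 \leq \|u\|_{\infty}^2$. Hence $\gg_u |A|$ forms $f \notin A$ contribute to \eqref{eqn:cut} with $\psi = u$. It follows that every ball of some radius $O_u(\log k)$ contains more than half of the vertices, which proves (1).

For (2), let $h$ have weight $\ell$. Put $H \coloneqq y^{\ell/2} h$ and $\psi \coloneqq |H|^2$, and scale $h$ so that $\nu(\psi) = 1$. Let $N : \HH_k \to \HH_{k + \ell}$ be multiplication by $H$, so that $N^{\ast} N = M_{\psi}$. By multiplicity one, $V$ is spanned by a set $A \subset \BB_k$, and the Hecke module generated by $hV$ is spanned by a set $A' \subset \BB_{k + \ell}$ with $N \Pi_A = \Pi_{A'} N \Pi_A$. By \eqref{eqn:QUE}, we have $\|NG\|^2 = 1 + o(1)$ for $g \in \BB_k$ and $\|N^{\ast} F\|^2 \leq \langle \psi F,F\rangle = 1 + o(1)$ for $f \in \BB_{k + \ell}$. Therefore
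\[\|\Pi_{A'} N (1 - \Pi_A)\|_{\HS}^2 = \|\Pi_{A'} N\|_{\HS}^2 - \|N \Pi_A\|_{\HS}^2 \leq (1 + o(1)) |A'| - (1 - o(1)) |A|.\]
On the other hand, $(1 - \Pi_A) M_{\psi} \Pi_A = (1 - \Pi_A) N^{\ast} \Pi_{A'} N \Pi_A$. By \eqref{eqn:cut}, the left-hand side above is thus at least $c|A|/(4 \|H\|_{\infty}^2)$, and (2) follows.
\end{proof}

\section{The Support of the Limit Measure}

In this section and the next, we suppose that Theorem \ref{thm:gap} is false. Then there is a sequence of weights $k \to \infty$ and of functions $b$ with $\|b\| = 1$ and $\sum_f b_f = 0$ along which the left-hand side of \eqref{eqn:gap} tends to zero.

Let $m_k \coloneqq |K|^2 \, \mu \otimes \mu$, which is a probability measure on $X \times X$. Both of its marginals equal $\sum_f |b_f|^2 |F|^2 \mu$, and this converges to $\nu$ by \eqref{eqn:QUE}. After passing to a subsequence, $m_k$ therefore converges weakly to a probability measure $m$ with both marginals equal to $\nu$. Let $S \subset \Hb \times \Hb$ be the preimage of the support of $m$. By Proposition \ref{prop:kernel},
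\begin{equation}
\label{eqn:level}
\psi(z) = \psi(w) \quad \text{for all } (z,w) \in S.
\end{equation}
We regard $\PGL_2(\R)$ as the full isometry group of $\Hb$, and we write $\wG \coloneqq \PGL_2(\Z)$.

\begin{proposition}
\label{prop:support}
For $m$-almost every $(z,w)$, we have $w \in \wG z$.
\end{proposition}

We first lift to the group. Let
\[\wX \coloneqq \wG \backslash \PGL_2(\R) = \PSL_2(\Z) \backslash \PSL_2(\R),\]
with Haar measure normalised to project to $\mu$ on $X$. We view each $F$ in the usual way as a function of weight $k$ on $\wX$, and $K$ as a function on $\wX \times \wX$. Let $R$ be a set of three representatives for the integer matrices of determinant $2$ modulo left multiplication by $\SL_2(\Z)$. It also represents those of determinant $\pm 2$ modulo $\mathrm{GL}_2(\Z)$. Thus $\TT \Phi(x) \coloneqq \sum_{\alpha \in R} \Phi(\alpha x)$ defines an operator on $L^2(\wX)$ that commutes with right translation by $\PGL_2(\R)$. Each $F$ is an eigenfunction of $\TT$ with a real eigenvalue, so
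\begin{equation}
\label{eqn:Hecke}
\sum_{\alpha \in R} K(\alpha x,x') = \sum_{\alpha \in R} K(x,\alpha x').
\end{equation}
Let $\Lambda \subset \PSL_2(\R)$ consist of the images of all products of integer matrices of determinant $1$ or $2$. This is a countable group. It is dense, as it contains the image of $\SL_2(\Z[\frac{1}{2}])$.

\begin{lemma}
\label{lem:stabiliser}
Every isometry of $\Hb$ that preserves $\psi$ lies in $\wG$.
\end{lemma}

\begin{proof}
These isometries form a closed group containing $\PSL_2(\Z)$. Its Lie algebra is stable under conjugation by $\SL_2(\Z)$, so it is either zero or $\mathfrak{sl}_2(\R)$. The latter is impossible since $\psi$ is nonconstant, so the group is discrete. It remains to recall that $\PSL_2(\Z)$ is a maximal discrete subgroup of $\PSL_2(\R)$, and that its normaliser in $\PGL_2(\R)$ is $\wG$.
\end{proof}

Call $z \in \Hb$ \emph{generic} if $\psi(\gamma z) \neq \psi(\gamma' z)$ whenever $\gamma,\gamma' \in \Lambda$ and $\gamma' \gamma^{-1} \notin \PSL_2(\Z)$. The generic points form a $\Lambda$-invariant set. It has full measure by Lemma \ref{lem:stabiliser}, because a nonzero real-analytic function vanishes only on a null set.

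\begin{lemma}
\label{lem:propagate}
Let $(z,w) \in S$ with $z$ generic. For every $\gamma \in \Lambda$, there exists $\gamma' \in \Lambda$ such that $(\gamma z,\gamma' w) \in S$. The same holds with the roles of $z$ and $w$ exchanged.
\end{lemma}

\begin{proof}
By induction, we may assume that $\gamma$ is an integer matrix of determinant $2$. Consider the six points
\[(\alpha \gamma z,w), \quad (\gamma z,\alpha w) \qquad (\alpha \in R).\]
For exactly one $\alpha$, the product $\alpha \gamma$ represents an element of $\PSL_2(\Z)$, and the corresponding point $(\alpha \gamma z,w)$ lies in $S$.

We claim that one of the other five points lies in $S$. By \eqref{eqn:Hecke}, each of the six functions $|K(\alpha z',w')|$, $|K(z',\alpha w')|$ is at most the sum of the other five. Square this inequality and integrate over a small ball of $(z',w')$ centred at $(\gamma z,w)$. If none of the five points were in $S$, then some neighbourhood of $(z,w)$ would have $m_k$-measure tending to zero, which is impossible.

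The two remaining points $(\alpha \gamma z,w)$ are not in $S$, by \eqref{eqn:level} and genericity. Hence $(\gamma z,\alpha w) \in S$ for some $\alpha \in R$. The argument is symmetric in $z$ and $w$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:support}]
The function $\chi \coloneqq \arctan \psi$ is real-analytic, and $0 < \|\nabla \chi\|_{\infty} < \infty$. Since $\Lambda$ is dense in $\PSL_2(\R)$, which acts transitively on unit tangent vectors, every tangent vector $v$ to $\Hb$ satisfies
\begin{equation}
\label{eqn:metric}
\sup_{\gamma \in \Lambda} |d(\chi \circ \gamma)(v)| = \|\nabla \chi\|_{\infty} |v|.
\end{equation}
In particular, the differentials of the functions $\chi \circ \gamma$ span each cotangent space. We may therefore cover $\Hb$ by countably many discs, on each of which some pair $\Xi = (\chi \circ \gamma_1',\chi \circ \gamma_2')$ is a real-analytic chart.

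Let $(z,w) \in S$ with both points generic, and take such a chart around $w$. By Lemma \ref{lem:propagate} and \eqref{eqn:level}, there exist $\gamma_1,\gamma_2 \in \Lambda$ such that $w = \sigma(z)$, where
\[\sigma \coloneqq \Xi^{-1} \circ (\chi \circ \gamma_1,\chi \circ \gamma_2).\]
We restrict $\sigma$ to the connected component of its open domain that contains $z$. Only countably many real-analytic maps $\sigma$ arise in this way. For each of them, and each $\gamma,\gamma' \in \Lambda$ for which $\chi \circ \gamma - \chi \circ \gamma' \circ \sigma$ is not identically zero, we discard all $z$ in the zero set of this function. Since the marginals of $m$ are $\nu$, the pairs $(z,w)$ that remain have full $m$-measure.

For such a pair, each equality $\chi(\gamma z) = \chi(\gamma' w)$ implies the identity $\chi \circ \gamma = \chi \circ \gamma' \circ \sigma$. Both halves of Lemma \ref{lem:propagate} then show that, on the domain of $\sigma$,
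\[\{\chi \circ \gamma : \gamma \in \Lambda\} = \{\chi \circ \gamma' \circ \sigma : \gamma' \in \Lambda\}.\]
By \eqref{eqn:metric}, we get $|d\sigma(v)| = |v|$ for all $v$, so $\sigma$ is the restriction of an isometry of $\Hb$. Moreover, $\chi(z) = \chi(w)$ gives $\chi = \chi \circ \sigma$ on an open set, and hence everywhere. Lemma \ref{lem:stabiliser} now shows that $\sigma \in \wG$.
\end{proof}

\section{Bounds for the Mass near the Diagonal}

The \emph{height} of $z \in \Hb$ is $\max_{\gamma \in \SL_2(\Z)} \Im(\gamma z)$. An integer matrix of determinant $2$ changes it by a factor of at most $2$. For $Y \geq 4$, let $X_Y \subset X$ be the set of points of height at most $Y$, so that $\nu(X_Y) = 1 - \frac{3}{\pi Y}$, and let $\wX_Y \subset \wX$ be its preimage. For $0 < \delta < 1$, let $B_{\delta} \coloneqq \{a \in \PGL_2(\R) : d(ai,i) < \delta\}$. We define functions on $\wX \times B_{\delta}$ by
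\[\Theta(x,a) \coloneqq 1_{\wX_Y}(x) K(x,xa), \qquad \vartheta(a) \coloneqq \frac{3}{\pi} \int_{\wX} \Theta(x,a) \, dx.\]
Norms of functions in this section are taken in $L^2(\wX \times B_{\delta})$, and $\TT$ acts on the variable $x$.

\begin{proposition}
\label{prop:diagonal}
Fix $Y \geq 4$, and then fix $\delta$ sufficiently small. Along our sequence,
\begin{align}
\label{eqn:large}
\liminf_{k \to \infty} \|\Theta\|^2 & \geq \nu(X_Y), \\
\label{eqn:invariant}
\limsup_{k \to \infty} \|(\TT - 3) \Theta\|^2 & \ll \frac{1}{Y}, \\
\label{eqn:mean}
\lim_{k \to \infty} \|\vartheta\| & = 0,
\end{align}
where the implied constant is absolute.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
By the spectral decomposition of $L^2(\wX)$ and the bounds of Deligne \cite{Del74} and Kim--Sarnak \cite{KS03} for Hecke eigenvalues, the norm of $\TT$ on the orthogonal complement of the constants is at most $\sqrt{2} (2^{7/64} + 2^{-7/64}) < 2.9$. Hence
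\[\|\Theta\| \leq \|\vartheta\| + 10 \|(\TT - 3) \Theta\|.\]
For $Y$ sufficiently large, this contradicts Proposition \ref{prop:diagonal}.
\end{proof}

\begin{proof}[Proof of \eqref{eqn:large}]
If $x$ lies over $z$, then $x B_{\delta}$ contains every point of $\wX$ that lies over some $w$ with $d(w,\wG z) < \delta$. Thus $\|\Theta\|^2$ is at least the $m_k$-measure of the open set where $z$ has height less than $Y$ and $d(w,\wG z) < \delta$. By Proposition \ref{prop:support}, this set has $m$-measure $\nu(X_Y)$.
\end{proof}

\begin{proof}[Proof of \eqref{eqn:invariant}]
We first treat $x \notin \wX_{Y/2}$. For such $x$, the value of $(\TT - 3) \Theta$ involves $\Theta$ only at points outside $\wX_{Y/4}$. Stabilisers in $\wG$ of points of $\Hb$ have order at most $6$. So if $\delta$ is small in terms of $Y$, the map $a \mapsto xa$ is at most six-to-one on $B_{\delta}$ for every $x \in \wX_Y$. This range therefore contributes
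\[\ll m_k\left((X \setminus X_{Y/4}) \times X\right) \ll \frac{1}{Y} + o(1).\]

Now let $x \in \wX_{Y/2}$, so that the cutoff equals $1$ at $x$ and at each $\alpha x$. Represent $x$ by an element of a fixed compact set $\Omega \subset \PSL_2(\R)$. Apply \eqref{eqn:Hecke} with $x' = \beta x a$ and sum over $\beta \in R$. On the left, the terms with $\alpha = \beta$ give $\TT \Theta(x,a)$. On the right, the terms with $\alpha \beta \in \wG$ give $3 \Theta(x,a)$. Hence
\[(\TT - 3) \Theta(x,a) = \sum_{\substack{\alpha,\beta \in R \\ \alpha \beta \notin \wG}} K(x,\alpha \beta x a) - \sum_{\substack{\alpha,\beta \in R \\ \alpha \neq \beta}} K(\alpha x,\beta x a).\]
Each of these twelve terms has the form $K(\gamma x,\gamma' x a)$ with $\gamma' \gamma^{-1} \notin \wG$. The map $(x,a) \mapsto (\gamma x,\gamma' x a)$ from $\Omega \times B_1$ to $\wX \times \wX$ is locally measure-preserving and has bounded fibres. So the integral of the square of such a term is $O_Y(m_k(Z_{\delta}))$, where $Z_{\delta}$ is the compact image in $X \times X$ of
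\[\{(\gamma z,w) : z \in \Omega i, \ d(w,\wG \gamma' z) \leq \delta\}.\]
We have $\limsup_k m_k(Z_{\delta}) \leq m(Z_{\delta})$, and $m(Z_{\delta}) \to m(Z_0)$ as $\delta \to 0$. If a point $(\gamma z,w)$ of $Z_0$ also satisfies $w \in \wG \gamma z$, then $z$ is fixed by one of countably many nontrivial isometries, and so lies in a null set. Thus $m(Z_0) = 0$ by Proposition \ref{prop:support}. For $\delta$ sufficiently small, this range therefore contributes at most $1/Y + o(1)$.
\end{proof}

\begin{proof}[Proof of \eqref{eqn:mean}]
Since $\vartheta$ is the orthogonal projection of $\Theta$ onto the functions independent of $x$,
\begin{equation}
\label{eqn:thetanorm}
\|\vartheta\|^2 = \langle \Theta,\vartheta\rangle = \sum_{f \in \BB_k} b_f \int_{\wX_Y} F(x) \overline{F^{\vartheta}(x)} \, dx, \qquad F^{\vartheta}(x) \coloneqq \int_{B_{\delta}} F(xa) \vartheta(a) \, da.
\end{equation}
For a rotation $t$ about $i$, write $F(xt) = \omega(t) F(x)$. Then $\Theta(x,ta) = \overline{\omega(t)} \Theta(xt,a)$, so that $\vartheta(ta) = \overline{\omega(t)} \vartheta(a)$. It follows that $F^{\vartheta}$ has weight $k$.

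The representation of $\PGL_2(\R)$ generated by $F$ is the discrete series of weight $k$, in which the vectors of weight $k$ are the multiples of $F$. Hence $F^{\vartheta} = \lambda F$, where
\[\lambda = \int_{B_{\delta}} \vartheta(a) \langle F(\cdot \, a),F\rangle \, da.\]
The matrix coefficient here does not depend on $f$. It vanishes when $\det a < 0$, and otherwise has absolute value $\cosh(d(ai,i)/2)^{-k}$, so the integral of its square is $4\pi/(k - 1)$. Thus $\lambda$ is independent of $f$, and $\lambda \ll k^{-1/2} \|\vartheta\|$. We insert this into \eqref{eqn:thetanorm} and use $\sum_f b_f = 0$ and $\sum_f |b_f| \ll \sqrt{k}$ to get
\[\|\vartheta\| \ll \frac{1}{\sqrt{k}} \left|\sum_{f \in \BB_k} b_f \int_{X_Y} |F|^2 \, d\mu\right| \ll \max_{f \in \BB_k} \left|\int_{X_Y} |F|^2 \, d\mu - \nu(X_Y)\right|.\]
This tends to zero by \eqref{eqn:QUE}.
\end{proof}

\section{Cyclic Moments}

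We prove Theorem \ref{thm:cyclic} by first evaluating sums in which prescribed indices are forced to coincide, and then applying M\"{o}bius inversion. Throughout, $\tau$ denotes a partition of $\{0,1,\ldots,r\}$ in which $0$ and $r$ lie in the same block. For matrices $M_1,\ldots,M_r$ indexed by $\BB_k$, let
\[S_{\tau}(M_1,\ldots,M_r) \coloneqq \sum \prod_{i = 1}^{r} M_i(f_{i - 1},f_i),\]
where the sum is over all $(f_0,\ldots,f_r)$ that are constant on the blocks of $\tau$ and have $f_0 = g$.

Call a set \emph{closed} if it is a union of blocks of $\tau$. For $1 \leq i < j \leq r$, declare $i$ and $j$ equivalent if the interval $[i,j - 1]$ is closed. As the closed sets form a Boolean algebra, this defines a noncrossing partition $\rho(\tau)$ of $\{1,\ldots,r\}$.

\begin{proposition}
\label{prop:graphs}
For bounded Lipschitz functions $\psi_1,\ldots,\psi_r$, uniformly for $g \in \BB_k$,
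\[S_{\tau}(M_{\psi_1},\ldots,M_{\psi_r}) = \prod_{B \in \rho(\tau)} \nu\left(\prod_{i \in B} \psi_i\right) + o(1).\]
\end{proposition}

\begin{lemma}
\label{lem:signs}
We have $|S_{\tau}(M_1,\ldots,M_r)| \leq \prod_i \|M_i\|$.
\end{lemma}

\begin{proof}
The indicator of $f_i = f_j$ is the expectation of $\epsilon(f_i) \epsilon(f_j)$, where $\epsilon : \BB_k \to \{\pm 1\}$ is uniformly random. Using an independent $\epsilon$ for each constraint, we express $S_{\tau}$ as the expectation of the $(g,g)$ entry of $D_0 M_1 D_1 \cdots M_r D_r$, where the $D_i$ are diagonal sign matrices.
\end{proof}

\begin{lemma}
\label{lem:trees}
Let $[p,q]$ be a minimal nonempty closed interval, and suppose that $p < q$. Let $N(f_p,f_q)$ be the sum of $\prod_{i = p + 1}^{q} M_i(f_{i - 1},f_i)$ over those $f_{p + 1},\ldots,f_{q - 1}$ for which $(f_p,\ldots,f_q)$ is constant on the blocks of $\tau$. Then
\[\|N\| \leq \max_{f,f'} |M_{p + 1}(f,f')| \prod_{i = p + 2}^{q} \|M_i\|.\]
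\end{lemma}

\begin{proof}
Consider the multigraph whose vertices are the blocks contained in $[p,q]$ and whose edges are the steps of the closed walk $p \to p + 1 \to \cdots \to q \to p$. The walk crosses each nontrivial cut a positive even number of times. If it crossed a cut only twice, then one side of that cut would be a proper closed subinterval of $[p,q]$, contrary to minimality. So every cut has at least four edges, and every partition of the vertices into $s \geq 2$ parts is crossed by at least $2s$ edges.

Delete the edges $q \to p$ and $p \to p + 1$. Every such partition is still crossed by at least $2(s - 1)$ edges. By the theorem of Nash-Williams and Tutte \cite{NW61,Tut61}, this condition guarantees two edge-disjoint spanning trees $T_1$ and $T_2$ in what remains.

Let $\xi,\eta \in \ell^2(\BB_k)$, and expand $\sum \xi(f_p) N(f_p,f_q) \eta(f_q)$ as a sum over labellings of the vertices. Bound each factor whose edge lies outside $T_1 \cup T_2$ by the largest entry of its matrix. By the Cauchy--Schwarz inequality, what is left is at most
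\[\left(\sum |\xi(f_p)|^2 \prod_{i \in T_1} |M_i(f_{i - 1},f_i)|^2\right)^{1/2} \left(\sum |\eta(f_q)|^2 \prod_{i \in T_2} |M_i(f_{i - 1},f_i)|^2\right)^{1/2}.\]
Root $T_1$ at the block of $p$ and $T_2$ at the block of $q$, and sum over the leaves in turn. Every row and column of $M_i$ has $\ell^2$-norm at most $\|M_i\|$, so this expression is at most $\|\xi\| \|\eta\| \prod_{i \in T_1 \cup T_2} \|M_i\|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:graphs}]
We use induction on $r$, both sides being $1$ when $r = 0$. Take a minimal nonempty closed interval $[p,q]$.

If $p = q$, then $0 < p < r$ and $f_p$ is unconstrained. Summing over it produces $M_{\psi_p} M_{\psi_{p + 1}}$. By Lemmata \ref{lem:Toeplitz} and \ref{lem:signs}, we may replace this by $M_{\psi_p \psi_{p + 1}}$ at a cost of $O(k^{-1/2})$. The indices $p$ and $p + 1$ lie in the same block of $\rho(\tau)$, and deleting the position $p$ does not affect whether an interval is closed. The claim therefore follows from the case $r - 1$.

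If $p < q$, then we use the fact that every entry of $M_{\psi_{p + 1}} - \nu(\psi_{p + 1})$ is $o(1)$, by \eqref{eqn:QUE}. Lemma \ref{lem:trees}, followed by Lemma \ref{lem:signs} for the remaining variables, allows us to replace $M_{\psi_{p + 1}}$ by the scalar $\nu(\psi_{p + 1})$ at a cost of $o(1)$. This identifies the positions $p$ and $p + 1$ and merges their blocks. No closed interval contains exactly one of $p$ and $p + 1$, since its intersection with $[p,q]$ would contradict minimality. Hence $\{p + 1\}$ is a block of $\rho(\tau)$, and the identification leaves the other blocks of $\rho(\tau)$ unchanged. The claim again follows from the case $r - 1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cyclic}]
We order partitions by refinement. Given a noncrossing partition $\rho$ of $\{1,\ldots,r\}$, consider the intervals $[i,j - 1]$ with $i < j$ in a common block of $\rho$. Let $\tau(\rho)$ be the partition of $\{0,\ldots,r\}$ into the atoms of the Boolean algebra that they generate. Then $\rho \leq \rho(\tau)$ if and only if $\tau \leq \tau(\rho)$. Applying \eqref{eqn:cumulants} to each block of $\rho(\tau)$ in Proposition \ref{prop:graphs}, we obtain
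\[S_{\tau} = \sum_{\rho \, : \, \tau \leq \tau(\rho)} \kappa_{\rho} + o(1).\]
Let $\tau_0$ be the least of the partitions $\tau$, whose only nonsingleton block is $\{0,r\}$. By M\"{o}bius inversion, the sum in the theorem is
\[\sum_{\tau} \operatorname{Mob}(\tau_0,\tau) S_{\tau} = \sum_{\rho \, : \, \tau(\rho) = \tau_0} \kappa_{\rho} + o(1).\]
If $\rho$ has a single block, then $\tau(\rho) = \tau_0$. Otherwise, being noncrossing, $\rho$ has a block that is a proper subinterval $[i,j]$ of $[1,r]$. Then $i - 1$ and $j$ lie in the same block of $\tau(\rho)$, so $\tau(\rho) \neq \tau_0$. The sum on the right is therefore $\kappa(\psi_1,\ldots,\psi_r)$.
\end{proof}

Finally, the cases $r = 1$ and $r = 2$ give $\sum_f |\langle uG,F\rangle|^2 \to \nu(u^2) = \frac{3}{\pi}$. Together with \eqref{eqn:Watson}, this proves \eqref{eqn:firstmoment}.

\end{document}
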